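\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ul}{\underline}
\newcommand{\scr}{\mathcal}
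\newcommand{\wequi}{\simeq}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tfib}{tfib}

\title{Stable $\A^1$-connectivity over Dedekind schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the one-dimensional case of Morel's stable connectivity conjecture, which Ayoub's counterexamples leave open.
The conjecture is false over $\Z$, and in fact over every noetherian scheme of positive finite dimension.
For $\P^1$-spectra, the loss of connectivity is exactly the dimension of the base.
In contrast, over a Dedekind scheme with perfect residue fields the conjecture is true for presheaves with framed transfers.
It follows that the homotopy sheaves of every motivic $\P^1$-spectrum over $\Z$ are strictly $\A^1$-invariant.
\end{abstract}

\maketitle

\section{Statement of results}
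Let $S$ be a non-empty noetherian scheme of finite dimension $d$.
Call a presheaf of spectra on $\Sm_S$ \emph{locally connective} if its Nisnevich homotopy sheaves $\ul\pi_i$ vanish for $i<0$.
Write $L$ for the motivic localization, whose image is the category $\SH^{S^1}(S)$ of $\A^1$-invariant Nisnevich sheaves of spectra.
The scheme $S$ has the \emph{stable connectivity property} if $L$ preserves locally connective presheaves.
Equivalently, the spectra
\[ \Sph[X] := L\Sigma^\infty_{S^1} X_+ \in \SH^{S^1}(S) \]
are locally connective for all $X \in \Sm_S$.
Morel proved that fields have this property \cite{morel} (see \cite{HK} for the presentation lemma over finite fields).
From it he deduced the description of the homotopy $t$-structures by homotopy sheaves, and the strict $\A^1$-invariance of these sheaves.
He conjectured that every regular base has the property.

Ayoub gave counterexamples over bases of dimension at least $2$ \cite{ayoub-counter}.
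Later work bounds the possible failure: for $X \in \Sm_S$ one has
\begin{equation} \label{eq:shifted}
\ul\pi_i \Sph[X] = 0 = \ul\pi_i(\Sigma^\infty_+ X)_* \quad\text{for } i < -d.
\end{equation}
Assuming infinite residue fields, this is due to Schmidt--Strunk for Dedekind schemes \cite{SS} and to Deshmukh--Hogadi--Kulkarni--Yadav for noetherian domains \cite{DHKY}.
The general case is due to Druzhinin \cite{druzhinin}.
As far as we know, it has remained open whether any shift is needed when $d=1$, for instance when $S = \Spec(\Z)$.

We show that the answer depends on the presence of transfers.
\begin{theorem} \label{thm:main}
Let $S$ be a non-empty noetherian scheme of finite dimension $d$.
\begin{enumerate}
\item If $d \ge 1$, there exists $X \in \Sm_S$ with \[ \ul\pi_{-1} \Sph[X] \ne 0. \]
  Thus $S$ has the stable connectivity property if and only if $d=0$.
\item There exists $X \in \Sm_S$ such that $\Sigma^\infty_+ X \in \SH(S)$ satisfies \[ \ul\pi_{-d}(\Sigma^\infty_+ X)_{-d} \ne 0. \]
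  Thus for $\P^1$-spectra the bound \eqref{eq:shifted} is sharp over every base.
\item Suppose that $d \le 1$ and that the non-generic points of $S$ have perfect residue fields.
  If $P$ is a locally connective presheaf of spectra with framed transfers, then $LP$ is locally connective.
  For every $E \in \SH(S)$, all the sheaves $\ul\pi_i(E)_j$ are strictly $\A^1$-invariant.
\end{enumerate}
\end{theorem}

The proofs of (1) and (3) have a parallel in Bachmann's determination of the very effective covers of $\KO$ and $\KGL$ \cite{bachmann}.
Those covers are defined by right adjoints, so there is no formal way to compute their pullbacks.
Bachmann works instead with framed or representable presheaves, whose pullbacks are known, and so reduces to residue fields.
We model another right adjoint, the direct image $j_*$ from the generic point.
For (1) the model of $j_*$ is a N\'eron model.
For (3) it is a framed presheaf, which we pull back to the residue field as in \cite{bachmann}.

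\begin{remark}
Druzhinin--Kolderup--{\O}stv{\ae}r \cite{DKO} also study framed presheaves over one-dimensional bases by separating the generic and closed fibers.
They obtain connectivity estimates, and a strict $\A^1$-invariance theorem under an additional hypothesis involving their trivial fiber topology.
No such hypothesis appears in (3).
Perfectness enters our proof only through the strict $\A^1$-invariance theorem over fields.
We do not determine whether \eqref{eq:shifted} is sharp for $S^1$-spectra when $d \ge 2$.
\end{remark}

\begin{example}
Consider the elliptic curves $E: y^2+xy=x^3+2$ and $B: y^2+y=x^3$ over $\Z[1/5190]$.
View $E$ and $E \times B$ as smooth schemes over $\Z$.
The proofs below, applied at the prime $2$, show that
\[ \ul\pi_{-1}\Sph[E \times B] \ne 0 \quad\text{and}\quad \ul\pi_{-1}(\Sigma^\infty_+ E)_{-1} \ne 0. \]
\end{example}

\begin{example}
Applying (3) to $\KGL$, we find that the Nisnevich sheaves of $K$-groups satisfy
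\[ H^*_\Nis(Y \times \A^1, \ul K_n) \wequi H^*_\Nis(Y, \ul K_n) \]
for all $Y \in \Sm_\Z$.
This does not use Gersten's conjecture.

On the other hand, for $X$ as in (1), some negative homotopy sheaf of $\Sph[X]$ is not strictly $\A^1$-invariant.
Otherwise the Nisnevich truncation $\tau_{<0}\Sph[X]$ would be motivically local.
The map $\Sph[X] \to \tau_{<0} \Sph[X]$ is null on $\Sigma^\infty_{S^1}X_+$, so it would be null, contradicting (1).
The same sheaf is a higher homotopy sheaf of the motivic space $\Omega^\infty\Sigma^n\Sph[X]$ for large $n$.
Hence Morel's unstable strict $\A^1$-invariance theorem also fails over every base of positive dimension.
\end{example}

\subsection*{Notation}
For $E \in \SH(S)$, we write $\ul\pi_i(E)_j$ for the Nisnevich sheaf associated with $Y \mapsto [\Sigma^i\Sigma^\infty_+ Y, \Gm^{\wedge j} \wedge E]$.
Presheaves are extended to essentially smooth schemes by continuity.
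In particular, their stalks are their values on henselizations of smooth schemes.
A \emph{framed presheaf} is a presheaf of spectra on the category $\Cor^\fr(S)$ of \cite{EHKSY} which takes finite sums to products.
It is \emph{connective} if all its values are.

\section{Proofs}
Let $i: S_0 \to S$ be a closed immersion with open complement $j$.
The localization theorem \cite[\S3, Theorem 2.21]{MV} gives a cofiber sequence
\begin{equation} \label{eq:loc}
j_\sharp j^* E \to E \to i_* i^* E
\end{equation}
for every $E \in \SH^{S^1}(S)$.
If $P$ is locally connective and $S_0$ is a finite disjoint union of spectra of fields, then $i^*LP \wequi Li^*P$ is locally connective by Morel's theorem.
Taking $S_0 = S_{\mathrm{red}}$, we see that schemes of dimension $0$ have the stable connectivity property.

We begin with the counterexample.
Over a discrete valuation ring, the free presheaf on a N\'eron model is already local.
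Over the residue field, localization creates new sections, and these cannot be lifted.
The first point is the familiar locality of birational presheaves.

\begin{lemma} \label{lemm:neron}
Let $V$ be a discrete valuation ring with fraction field $K$, and let $\scr N$ be the N\'eron model of an abelian variety $A/K$.
For $Y \in \Sm_V$ with connected components $Y_\alpha$, put
\[ \Z[\scr N](Y) = \bigoplus_\alpha \Z[\scr N(Y_\alpha)]. \]
Then $\Z[\scr N]$, viewed as a presheaf of discrete spectra, is motivically local.
\end{lemma}
\begin{proof}
For $Y$ connected, the N\'eron property and Weil's extension theorem \cite[\S4.4]{BLR} give $\scr N(Y) = A(Y_K) = A(K(Y))$.
Hence $\Z[\scr N]$ inverts dense open immersions.
It is $\A^1$-invariant because abelian varieties contain no rational curves.

Consider a Nisnevich square, given by $W \subset Y$ open and $Y' \to Y$ \'etale, with $Y$ connected.
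If $W$ is empty, then $Y' \to Y$ is an isomorphism.
Otherwise both $W \subset Y$ and $W \times_Y Y' \subset Y'$ are dense.
In either case $\Z[\scr N]$ sends two parallel sides of the square to isomorphisms, so it sends the square to a cartesian square of spectra.
\end{proof}

Now let $k$ be a field with algebraic closure $\bar k$, and let $B/k$ be an elliptic curve.
Choose a prime $\ell$ invertible in $k$ and a non-zero class $\chi \in H^1_\et(B_{\bar k}, \Z/\ell)$.
Writing $(z)$ for the Kummer class of the coordinate on $\Gm$, put
\[ \theta = (z) \cup \chi \in H^2_\et((\Gm \times B)_{\bar k}, \mu_\ell). \]
The presheaf $T(Y) = R\Gamma_\et(Y_{\bar k}, \mu_\ell)[2]$ on $\Sm_k$ is motivically local.
Thus $\theta$ defines a map \[ \theta: \Sph[\Gm \times B] \to T \in \SH^{S^1}(k). \]
We use it to detect a new section.
Its image will be a Brauer class ramified along a plane cubic, of the kind used by Artin--Mumford \cite{AM}.

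\begin{lemma} \label{lemm:theta}
Let $k(u,w)$ be the function field of $\A^2_k$.
\begin{enumerate}
\item The class $\theta$ pulls back to zero along every $\bar k$-morphism $\Spec \bar k(u,w) \to (\Gm \times B)_{\bar k}$.
\item The map $\theta: \pi_0 \Sph[\Gm \times B](k(u,w)) \to H^2_\et(\bar k(u,w), \mu_\ell)$ is non-zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Every rational map from $\A^2_{\bar k}$ to $B_{\bar k}$ is constant, so $\chi$ already pulls back to zero.

(2) Put $M = \Sph[\Gm \times B]$ and let $\varphi(u,w) = 0$ be a Weierstrass equation for $B$.
It defines a closed point $x \in \A^1_{k(u)}$ with residue field $k(B)$.
Let $O$ be the henselian local ring at $x$.
Since $B$ is smooth, the generic point $\Spec k(B) \to B$ extends to a $k$-morphism $b: \Spec O \to B$.
The point $(\varphi, b) \in (\Gm \times B)(O[1/\varphi])$ defines a class $[\varphi,b] \in \pi_0 M(O[1/\varphi])$.

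Nisnevich excision gives an exact sequence
\[ \pi_0 M(\A^1_{k(u)} \setminus x) \oplus \pi_0 M(O) \to \pi_0 M(O[1/\varphi]) \to \pi_{-1} M(\A^1_{k(u)}). \]
The last group is $\pi_{-1}M(k(u))$, which vanishes by Morel's theorem.
So there are $\sigma \in \pi_0 M(k(u,w))$ and $\tau \in \pi_0 M(O)$ with $\sigma = [\varphi,b] + \tau$ over $O[1/\varphi]$.

Since $B$ is geometrically integral, $\bar O = O \otimes_k \bar k$ is a henselian discrete valuation ring with uniformizer $\varphi$ and residue field $\bar k(B)$.
Over its fraction field we have
\[ \theta(\sigma) = (\varphi) \cup b^*\chi + \theta(\tau). \]
Both $b^*\chi$ and $\theta(\tau)$ are defined over $\bar O$.
Hence the residue of $\theta(\sigma)$ is, up to sign, the image of $\chi$ in $H^1_\et(\bar k(B), \Z/\ell)$.
This image is non-zero because $B_{\bar k}$ is normal.
\end{proof}

For an element $t$ of the maximal ideal of a local ring $R$, denote by $C(t) \subset \P^2_R$ the cubic
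\[ y^2 + xy = x^3 + t. \]
Its discriminant is $-t(1+432t)$, so it is an elliptic curve over $R[1/t]$.
Over $R/t$ it is the base change of the nodal cubic $C_0: y^2+xy=x^3$ over $\Z$.
The slope $y/x$ exhibits $C_0$ as $\P^1_\Z$ with the sections $0$ and $-1$ identified.
In particular, the smooth locus of $C_0$ is $\Gm$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Choose $s \in S$ such that $R = \scr O_{S,s}$ has dimension $1$, and write $k$ for its residue field.
Smooth $R$-schemes spread out to smooth $S$-schemes, and $L$ commutes with essentially smooth base change.
We may therefore assume that $S = \Spec R$.

Let $t$ be a parameter of $R$, so that $\Spec R[1/t]$ is the complement of the closed point $i: \Spec k \to S$.
Let $\scr E$ be the smooth locus of $C(t)$ over $R$.
Choose an elliptic curve $B/k$ and lift its Weierstrass equation to obtain an elliptic curve $\scr B/R$.
Then $\scr X = \scr E \times_R \scr B$ is a semi-abelian scheme with closed fiber $\Gm \times B$.
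We take $X = \scr X[1/t]$.

Let $U$ be the henselization of $\A^2_R$ at the generic point of the closed fiber, so that $U_k = \Spec k(u,w)$.
Applying \eqref{eq:loc} to $\Sph[\scr X]$ gives an exact sequence
\[ \pi_0 \Sph[\scr X](U) \xrightarrow{r} \pi_0 \Sph[\Gm \times B](k(u,w)) \to \pi_{-1}\Sph[X](U). \]
We shall prove that $\theta \circ r = 0$.
By Lemma \ref{lemm:theta}(2), $r$ is then not surjective, and so the stalk $\pi_{-1}\Sph[X](U)$ is non-zero.

Let $V$ be a localization at a maximal ideal of the normalization of an irreducible component of $\Spec R$.
By the Krull--Akizuki theorem, $V$ is a discrete valuation ring whose residue field is finite over $k$.
Embed this residue field in $\bar k$.
Since $t \ne 0$ in $V$, the generic fiber of $\scr X_V$ is an abelian surface.
Let $\scr N$ be its N\'eron model.
Being semi-abelian, $\scr X_V$ is the identity component of $\scr N$ \cite[\S7.4, Proposition 3]{BLR}.
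Extend $\theta$ by zero on the other components, obtaining $\tilde\theta \in H^2_\et(\scr N_{\bar k}, \mu_\ell)$.

The presheaf $Y \mapsto R\Gamma_\et(Y_{\bar k}, \mu_\ell)[2]$ on $\Sm_V$ is a sheaf of complexes of abelian groups, so $\tilde\theta$ classifies a map to it from $\Z[\scr N]$.
For $Y \in \Sm_R$ put $G(Y) = \Z[\scr N](Y_V)$.
We obtain a map $G \to i_*T$, and $G$ is motivically local by Lemma \ref{lemm:neron}.
The inclusion $\scr X_V \subset \scr N$ is a section of $G$ over $\scr X$ which maps to $\theta$.
Consequently the composite $\Sph[\scr X] \to i_*\Sph[\Gm \times B] \to i_* T$ factors through $G$.

The image of $\pi_0 G(U)$ in $H^2_\et(\bar k(u,w), \mu_\ell)$ is generated by pullbacks of $\tilde\theta$ along $\bar k$-morphisms $\Spec \bar k(u,w) \to \scr N_{\bar k}$.
These vanish by Lemma \ref{lemm:theta}(1), and so $\theta \circ r = 0$.
\end{proof}

For $\P^1$-spectra we use a product of the same cubics, and detect the class in negative $K$-theory.
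For $E \in \SH(\Z)$ and a scheme $Y$, write $E(Y) = \map_{\SH(Y)}(\one, E_Y)$.
This presheaf satisfies cdh descent, and $\KGL(Y) = \KH(Y)$ \cite{cisinski}.

The normalization square of $C_0$ has a boundary map $\pi_0\one(\Z)^{\oplus 2} \to \pi_{-1}\one(C_0)$.
Let $\delta$ be the image of $(1,0)$.
The same square and the projective bundle formula give
\[ \KH(C_0 \times Y) \wequi \KH(Y)^{\oplus 2} \oplus \Sigma^{-1}\KH(Y), \]
where the last summand is included by multiplication by $\delta$.
If $Y$ is regular, then $\KH(Y) = K(Y)$ is connective.
By induction on $n$ we find in this case that
\begin{equation} \label{eq:nodal}
\KH_m(C_0^n \times Y) = 0 \text{ for } m < -n \quad\text{and}\quad \delta^{\times n}: K_0(Y) \xrightarrow{\wequi} \KH_{-n}(C_0^n \times Y).
\end{equation}

Let $R$ be a noetherian local ring and $t_1, \dots, t_d \in \m_R$.
Put
\[ t = t_1 \cdots t_d, \quad C = C(t_1) \times_R \dots \times_R C(t_d) \quad\text{and}\quad X = C[1/t]. \]
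For $I \subset \{1, \dots, d\}$, let $C_I \subset C$ be the vanishing locus of the $t_i$ with $i \in I$.
The $R$-scheme $X$ is smooth with trivial tangent bundle of rank $d$, and $C$ is a compactification of it.
Relative purity and localization \cite{ayoub-six}, followed by descent for closed covers, give equivalences
\begin{equation} \label{eq:cube}
\Gamma(R; E) := \map_{\SH(R)}(S^{2d,d}, E \wedge \Sigma^\infty_+ X) \wequi \fib\big(E(C) \to E(C_{R/t})\big) \wequi \tfib_I E(C_I).
\end{equation}
They are natural in $E$ and in $(R, t_1, \dots, t_d)$.

The last vertex of the cube is the value of $E$ on $C_0^d \times \Spec R/(t_1, \dots, t_d)$, and its $d$-fold desuspension maps to the total fiber.
Hence $\delta^{\times d}$ defines a natural class
\[ \alpha_R \in \pi_{-2d}\Gamma(R; \one) = [S^{-d} \wedge \Gm^{\wedge d}, \Sigma^\infty_+ X]. \]

\begin{lemma} \label{lemm:regular}
Let $A$ be a regular local ring with regular system of parameters $t_1, \dots, t_d$, and let $A \subset A'$ be a finite extension with $A'$ a local domain.
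The image of $\alpha_{A'}$ in $\pi_{-2d}\Gamma(A'; \KGL)$ has infinite order.
\end{lemma}
\begin{proof}
First suppose that $A'=A$.
We have $C_I = C_0^{|I|} \times Y_I$, where $Y_I$ is the fiber product over $A_I = A/(t_i : i \in I)$ of the $C(t_i)$ with $i \notin I$.
We claim that $Y_I$ is regular.
By properness it suffices to check this at points of the closed fiber.
Given such a point, let $J$ be the set of indices for which its coordinate is the node.
Near the point, $Y_I$ is smooth over
\[ A_I[x_i, y_i : i \in J]/(y_i^2 + x_iy_i - x_i^3 - t_i : i \in J). \]
This ring is regular at the origin of the closed fiber, because the linear terms $t_i$ of the equations are independent.
The claim follows.

By \eqref{eq:nodal}, $\Sigma^{-|I|}\KH(C_I)$ is $(-2|I|)$-connective.
The cofiber of
\[ \Sigma^{-d}\KH(C_0^d \times \Spec A/\m_A) \to \Gamma(A;\KGL) \]
is a finite extension of these spectra for $|I| < d$, so it is $(-2d+2)$-connective.
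The displayed map is thus an isomorphism on $\pi_{-2d}$.
Using \eqref{eq:nodal} again, $\pi_{-2d}\Gamma(A; \KGL) \wequi \Z$ is generated by the image of $\alpha_A$.

In general, $A'$ is a perfect $A$-module, $C$ is flat over $A$, and $t$ is a non-zero-divisor in $A$ and in $A'$.
By Tor-independent base change, the pushforwards in $\KH$ along $C_{A'} \to C$ and $C_{A'/t} \to C_{A/t}$ are compatible.
Via the middle term of \eqref{eq:cube}, they induce a map $\Gamma(A';\KGL) \to \Gamma(A;\KGL)$.
Its composite with the pullback is multiplication by $[A'] \in K_0(A) = \Z$, which is the positive rank of $A'$.
Hence the pullback is injective on $\pi_{-2d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
If $d=0$, take $X=S$.
Otherwise choose $s \in S$ such that $R = \scr O_{S,s}$ has dimension $d$.
Let $A'$ be a $d$-dimensional quotient of the completion $\hat R$ by a minimal prime.
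By prime avoidance, there are $t_1, \dots, t_d \in \m_R$ whose images form a system of parameters of $A'$.
If $A'$ has mixed characteristic $(0,p)$, we can and do take $t_1 = p$.
Cohen's structure theorem \cite[\S29]{matsumura} shows that $A'$ is finite over a regular local subring $A$ with regular parameters $t_1, \dots, t_d$.
Explicitly, $A$ is the ring of power series in $t_1, \dots, t_d$ over a coefficient field, or in $t_2, \dots, t_d$ over a Cohen ring.

By Lemma \ref{lemm:regular} we have $\alpha_{A'} \ne 0$.
The map $R \to A'$ factors through the henselization $R^h$, so $\alpha_{R^h} \ne 0$.
After spreading out $X$ to a smooth $S$-scheme, this is a non-zero element in the stalk of $\ul\pi_{-d}(\Sigma^\infty_+ X)_{-d}$ at $s$.
\end{proof}

It remains to show that transfers remove the obstruction found in (1).
We need the following facts about framed presheaves.
\begin{enumerate}
\item[(F1)] Forgetting transfers commutes with motivic localization \cite[\S3.2]{EHKSY}.
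  In particular, if $P$ is framed then so is $LP$.
\item[(F2)] For $f: S' \to S$, let $f^*_\fr$ be the left adjoint of $f_*$ on framed presheaves.
  It preserves connective objects, and for $P$ connective the exchange map $f^*LP \to Lf^*_\fr P$ is an equivalence in $\SH^{S^1}(S')$ \cite[Lemma 16]{hoyois}.
\item[(F3)] If $Q$ is a connective framed presheaf over a perfect field, then $LQ$ is the Nisnevich sheafification of $|Q(\Delta^\bullet \times -)|$; see \cite{GP} and \cite[Theorem 3.4.11]{EHKSY}.
  In particular, $\ul\pi_0 Q \to \ul\pi_0 LQ$ is an epimorphism.
\end{enumerate}
The references treat presheaves of spaces.
The spectral versions follow by applying them to the spaces $\Omega^\infty\Sigma^n P$.

In the next two lemmas, $R$ is a one-dimensional noetherian local ring with residue field $k$.
We write $i: \Spec k \to \Spec R$ for the closed point and $j: \eta \to \Spec R$ for its complement, which has dimension $0$.
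The first lemma does not involve transfers.
It is a variant of the effacement argument of \cite{CTHK}, in the relative form found in \cite{SS,druzhinin,DKO}.
We include a proof which works for all residue fields.

\begin{lemma} \label{lemm:generic}
If $F \in \SH^{S^1}(\eta)$ is locally connective, then so is $j_*F$.
\end{lemma}
\begin{proof}
Let $U$ be the henselization of a smooth $R$-scheme at a point $y$ of the closed fiber.
We must show that every $\gamma \in \pi_m F(U_\eta)$ with $m<0$ is zero.

We first simplify $U$.
Choose \'etale coordinates near $y$, ordered so that the first $e$ of them form a transcendence basis of $k(y)/k$.
Let $R_1$ be the henselization of $\A^e_R$ at the generic point of the closed fiber.
Let $R'$ be the finite \'etale local $R_1$-algebra whose residue field is the separable closure of $R_1/\m_{R_1}$ in $k(y)$.
Then $R'$ has dimension $1$ and maximal ideal $\m_R R'$, and $U$ is an $R'$-scheme by Hensel's lemma.
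The remaining coordinates $z_1, \dots, z_n$ define a pro-\'etale map $q: U \to \A^n_{R'}$, sending $y$ to a closed point $a$ of the closed fiber.
The extension $k(y)/k(a)$ is both separable and purely inseparable.
Hence $U$ is the henselization of $\A^n_{R'}$ at $a$.

Since $F$ is locally connective, $\gamma$ vanishes at the generic points of $U_\eta$.
It therefore vanishes outside a nowhere dense closed subset $Z \subset U_\eta$.
We may assume that $Z$ is non-empty, and hence that $n \ge 1$.
Let $\xi$ be the generic point of the closed fiber of $\A^n_{R'}$.
Its local ring has dimension $1$, so its proper generizations are generic points of $\A^n_{R'}$.
The finitely many generic points of $Z$ are mapped by $q$ to points which are neither generic nor equal to $\xi$.
So $\xi$ is not in the closure of $q(Z)$.
In other words, there is $g \in R'[z_1, \dots, z_n]$ which vanishes on $q(Z)$ and is non-zero modulo $\m_{R'}$.
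Note that $g(a)=0$, since $Z \ne \emptyset$.
After a substitution $z_h \mapsto z_h + z_n^{N_h}$ for $h<n$, the reduction of $g$ is a unit multiple of a monic polynomial in $z_n$.

Let $W$ be the henselization of $\A^{n-1}_{R'}$ at the image of $a$.
The closed fiber of $\{g=0\} \subset \A^1_W$ over $W$ is finite.
As $W$ is henselian, $\{g=0\}$ has an open and closed subscheme $Z'$ which is finite over $W$ and local with closed point $a$.
The scheme $U$ is the henselization of $\A^1_W$ at $a$, and $Z'$ is henselian.
Thus $\{g=0\} \subset U$ maps isomorphically to $Z'$.
Moreover $Z'$ is closed in $\P^1_W$, being finite over $W$.

The class $\gamma \in \pi_m (j_*F)(U)$ vanishes on $U \setminus Z'$.
By Nisnevich excision, it is the restriction of a class $\gamma' \in \pi_m(j_*F)(\P^1_W)$ which vanishes on $\P^1_W \setminus Z'$, and in particular on the section $\infty$.
By $\A^1$-invariance, $\gamma'$ vanishes on $\P^1_W \setminus 0$, hence on the section $1$, and hence on $\A^1_W$.
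So $\gamma = 0$.
\end{proof}

The second lemma is the statement that fails without transfers, for instance for the presheaves $\Z[\scr N]$ used above.
The lifting of framed correspondences in its proof also underlies Hoyois' localization theorem \cite{hoyois}.

\begin{lemma} \label{lemm:lift}
Suppose that $k$ is perfect.
Let $G$ be a framed presheaf over $R$ which is motivically local and locally connective.
Let $U$ be the henselization of a smooth $R$-scheme at a point of the closed fiber.
Then $(i^*G)(U_k)$ is connective, and \[ \pi_0 G(U) \to \pi_0 (i^*G)(U_k) \] is surjective.
\end{lemma}
\begin{proof}
Let $P$ be the sectionwise connective cover of $G$.
It is framed, and $P \to G$ is a Nisnevich equivalence.
By (F2) we have $i^*G \wequi Li^*_\fr P$, which is locally connective by Morel's theorem.
The map in question is the composite
\[ \pi_0 P(U) \to \pi_0 (i^*_\fr P)(U_k) \to \pi_0 (Li^*_\fr P)(U_k). \]
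The second map is surjective by (F3), since $U_k$ is a henselization of a smooth $k$-scheme.

For the first map, choose a map to $P$ from a sum of group completed representable framed presheaves which is sectionwise surjective on $\pi_0$.
The functor $i^*_\fr$ preserves sums and such surjections, and it acts on representables by base change.
It is thus enough to show that for $Y \in \Sm_R$, every framed correspondence from $U_k$ to $Y_k$ lifts to one from $U$ to $Y$.

Such a correspondence consists of a finite syntomic $U_k$-scheme $Z_0$, a map $Z_0 \to Y$, and a path from the cotangent complex of $Z_0/U_k$ to $0$ in $K(Z_0)$.
Syntomic algebras lift along surjections \cite[Tag 07M8]{stacks}.
Since $U$ is henselian, any lift of $Z_0$ has an open and closed subscheme $Z$ which is finite over $U$ and still lifts $Z_0$.
The scheme $Z$ is a finite disjoint union of henselian local schemes, whose closed points lie in $Z_0$.
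As $Y$ is smooth, the map $Z_0 \to Y$ extends to $Z$.
Finally, $K_0(Z) \to K_0(Z_0)$ is bijective, and $K_1(Z) = \scr O(Z)^\times \to \scr O(Z_0)^\times = K_1(Z_0)$ is surjective.
So the path lifts as well.
\end{proof}

Combining the two lemmas gives the positive result.
\begin{theorem} \label{thm:framed}
Let $S$ be a noetherian scheme of dimension at most $1$ whose non-generic points have perfect residue fields.
Let $P$ be a framed presheaf over $S$.
\begin{enumerate}
\item If $P$ is locally connective, then so is $LP$.
\item If $P$ is motivically local, then all the sheaves $\ul\pi_n P$ are strictly $\A^1$-invariant.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Replacing $P$ by its sectionwise connective cover, we may assume that $P$ is connective.
Put $E = LP$, and let $U$ be the henselization of a smooth $S$-scheme at a point above $s \in S$.
We must show that $E(U)$ is connective.
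Using (F2), we may replace $S$ by the spectrum of $R = \scr O_{S,s}$.
The case of dimension $0$ was treated at the beginning of this section, so suppose that $\dim R = 1$.

By the case of dimension $0$, the spectrum $j^*E$ is locally connective.
Hence $G = j_*j^*E$ is locally connective by Lemma \ref{lemm:generic}.
It is given by $Y \mapsto E(Y_\eta)$, so it is framed by (F1).
Since $j^*G \wequi j^*E$, localization \eqref{eq:loc} yields two cofiber sequences
\[ (j_\sharp j^*E)(U) \to G(U) \to (i^*G)(U_k) \quad\text{and}\quad (j_\sharp j^*E)(U) \to E(U) \to (i^*E)(U_k). \]
By Lemma \ref{lemm:lift}, the first one exhibits $(j_\sharp j^*E)(U)$ as the fiber of a map of connective spectra which is surjective on $\pi_0$.
It is therefore connective.
The spectrum $(i^*E)(U_k)$ is connective by Morel's theorem.
The second sequence now shows that $E(U)$ is connective.

(2) This follows from (1) by Morel's argument \cite[\S6.2]{morel}, which we recall.
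Let $P_{\ge n}$ be the $n$-connective cover of $P$ in Nisnevich sheaves of spectra.
It is the sheafification of the sectionwise $n$-connective cover, which is framed.
By (1), $L(P_{\ge n})$ is locally $n$-connective.
Hence the canonical map $L(P_{\ge n}) \to P$ lifts to $P_{\ge n}$.
The composite $P_{\ge n} \to L(P_{\ge n}) \to P_{\ge n}$ is a map over $P$, and so it is homotopic to the identity.
Thus $P_{\ge n}$ is a retract of a local object, and is itself local.
The cofiber of $P_{\ge n+1} \to P_{\ge n}$ is then local too.
This cofiber is $Y \mapsto R\Gamma_\Nis(Y, \ul\pi_n P)[n]$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
The first assertion is Theorem \ref{thm:framed}(1).
By the reconstruction theorem $\SH(S) \wequi \SH^\fr(S)$ \cite[Theorem 18]{hoyois}, the motivically local presheaf $Y \mapsto \map(\Sigma^\infty_+ Y, \Gm^{\wedge j} \wedge E)$ has framed transfers for every $E \in \SH(S)$ and $j \in \Z$.
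The second assertion therefore follows from Theorem \ref{thm:framed}(2).
\end{proof}

\end{document}
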